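\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=0.8in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spr}{spr}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Fundamental gap on the sphere]{Fundamental Gap of Convex Domains on the Sphere --- the second term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The fundamental gap of a convex domain of diameter $D$ in $\Sp^n$ is known to be at least $3\pi^2/D^2$. We prove that the optimal lower bound exceeds this by a quantity comparable to $n/D$, with absolute constants, for all $n\ge2$ and $0<D\le\pi$. We find the sharp coefficient of $1/D$ as $D\to0$, and show that the hemisphere has the smallest gap of all convex domains. The proof also gives the quantitative gap inequality in $\R^n$ with the optimal exponent.
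\end{abstract}
\maketitle

\section{Introduction}
Let $\lambda_1<\lambda_2$ be the first two Dirichlet eigenvalues of the Laplacian on a bounded domain $\Omega$, and let
\[
\Gamma(\Omega)=\lambda_2-\lambda_1
\]
be its \emph{fundamental gap}. Andrews and Clutterbuck \cite{AC} proved that $\Gamma\ge3\pi^2/D^2$ for convex domains of diameter $D$ in $\R^n$. On the unit sphere $\Sp^n$ this inequality is due to Seto, Wang and Wei \cite{SWW} and He and Wei \cite{HW} for $n\ge3$, and to Dai, Seto and Wei \cite{DSW} for all $n\ge 2$. For $n>3$ the model used in \cite{SWW,HW} gives slightly more, but the gain is $O(D^2)$ as $D\to0$ \cite{DSW}. A log-concavity estimate of F.-Y. Wang \cite{W00} leads to the lower bounds $\sqrt{n^2+4\lambda_1}-1$ and $\pi^2/D^2+\frac12(\sqrt{n^2+4\lambda_1}-1)$; see \cite[\S2.1]{KNTW}. In $\R^n$, Amato, Bucur and Fragal\`a \cite{ABF} added a term $c_nw^6/D^8$ to $3\pi^2/D^2$, where $w$ is the width, and left open whether the exponent $6$ is optimal.

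In this paper we study the best possible bound on the sphere,
\[
\Gamma_n(D)=\inf\{\Gamma(\Omega):\ \Omega\subset\Sp^n\text{ convex},\ \diam\Omega\le D\},\qquad n\ge2,\quad 0<D\le\pi .
\]
A convex domain in $\Sp^n$ means the intersection of $\Sp^n$ with a nonempty open convex cone other than $\R^{n+1}$. No smoothness or strict convexity is assumed.

\begin{theorem}\label{main}
There are absolute constants $c,C>0$ such that for all $n\ge2$ and $0<D\le\pi$,
\[
\frac{3\pi^2}{D^2}+c\,\frac nD\ \le\ \Gamma_n(D)\ \le\ \frac{3\pi^2}{D^2}+C\,\frac nD .
\]
\end{theorem}

By scaling, $\Gamma\ge 3\pi^2/D^2+cn\sqrt K/D$ in constant curvature $K>0$. Thus the correction is of order $\sqrt K$, whereas that of the earlier model is of order $K^2$.

The proof rests on two estimates. The first is a comparison with a model whose potential depends on $\lambda_1$. It is effective for thin domains. Put $\Lambda=\lambda_1+\frac{(n-1)^2}4$, and let $\bar\lambda_i(a,D)$ be the Dirichlet eigenvalues of $-\frac{d^2}{dt^2}+a\sec^2t$ on $(-\frac D2,\frac D2)$.

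\begin{theorem}\label{comp}
Let $\Omega\subset\Sp^n$ be a convex domain. If $\diam\Omega\le D<\pi$ and $\bar\lambda_1(a,D)\le\Lambda$, then
\begin{equation}\label{comp1}
\Gamma(\Omega)\ge\bar\lambda_2(a,D)-\bar\lambda_1(a,D).
\end{equation}
For any diameter,
\begin{equation}\label{comp2}
\Gamma(\Omega)\ \ge\ 1+\sqrt{(n-1)^2+4\lambda_1}\ \ge\ n+2 .
\end{equation}
Equality holds on the left exactly when $\diam\Omega=\pi$, and on the right exactly for a hemisphere.
\end{theorem}

The models of \cite{SWW,HW} and \cite{DSW} correspond to $a=\frac{(n-1)(n-3)}4$ and $a=0$.

The second estimate is Euclidean, and is effective for domains which are not too thin. For a bounded convex domain $\omega\subset\R^d$ with $L^2$-normalized first eigenfunction $\phi$, let $\spr(\omega)$ be the maximum of $\E|Y-Y'|^2$ over all pairs of random points which both have density $\phi^2$. Define the scale invariant constant
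\[
\kappa_d=\inf_\omega\lambda_1(\omega)\spr(\omega).
\]
Independent points and the uncertainty principle give $\kappa_d\ge d^2/2$. On a centered interval the best choice is $Y'=-Y$, so $\kappa_1=\frac{\pi^2}3-2$.

\begin{theorem}\label{euc}
Let $\Omega\subset\R^n$, $n\ge2$, be a convex domain of diameter $D$.
\begin{enumerate}
\item[(a)] With an absolute constant $c>0$, we have $\displaystyle\Gamma(\Omega)\ge\frac{3\pi^2}{D^2}+\frac{c\,n^2}{D^4\lambda_1}$.
\item[(b)] For fixed $n$, as $D^2\lambda_1\to\infty$, we have $\displaystyle\Gamma(\Omega)\ge\frac{3\pi^2}{D^2}+\frac{3\pi^2\kappa_{n-1}-o(1)}{D^4\lambda_1}$. The constant is sharp.
\end{enumerate}
\end{theorem}

If $\rho$ is the inradius, then $\lambda_1\le Cn^2/\rho^2$ and $w\le(n+1)\rho$. So (a) gives an excess of at least $c\rho^2/D^4$, and lowers the exponent of \cite{ABF} from $6$ to $2$. Thin boxes show that $2$ is optimal.

We also obtain the sharp constants in Theorem \ref{main} at each end of the range of parameters.

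\begin{theorem}\label{asym}
We have $\Gamma_n(\pi)=n+2$. For fixed $D$, $\Gamma_n(D)/n\to1/\sin\frac D2$ as $n\to\infty$. For fixed $n$,
\begin{equation}\label{twoterm}
\Gamma_n(D)=\frac{3\pi^2}{D^2}+\frac{3\sqrt{\kappa_{n-1}/2}+o(1)}{D}\qquad\text{as }D\to0 .
\end{equation}
In particular, on $\Sp^2$ the coefficient of $1/D$ is $3\sqrt{\pi^2/6-1}=2.409\ldots$
\end{theorem}

\begin{remark}
We do not compute a numerical value for $c$ in Theorems \ref{main} and \ref{euc}. Nor do we evaluate $\kappa_d$ for $d\ge2$, or $\Gamma_n(D)$ exactly for $D<\pi$.
\end{remark}

\subsection*{Outline of the paper}
Section 2 collects standard facts. In \S3 we prove Theorem \ref{comp} by a four-point maximum principle applied to the nodal domains of a second eigenfunction. It descends from the methods of \cite{Ko,AC,SWW}, but needs no log-concavity estimate. The potentials $a\sec^2t$ occur in \cite{HW,DSW} in the construction of barriers. In \S4 we prove Theorem \ref{euc}. There we use coupling by reflection, which was applied to the gap problem in \cite{GLL,CWY}, and an interpolation of controlled diffusions in the spirit of Borell \cite{Bo}. Theorem \ref{main} is proved in \S5, and Theorem \ref{asym} in \S6.

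\section{Preliminaries}
The letters $c,C$ denote positive constants, which are absolute unless we have fixed the dimension.

\subsection{The model}
In Fermi coordinates about an equator, the metric of $\Sp^n$ is $dt^2+\cos^2t\,g_{\Sp^{n-1}}$. Multiplication by $\cos^{(n-1)/2}t$ transforms $-\Delta+\frac{(n-1)^2}4$ into
\begin{equation}\label{fermi}
-\partial_t^2+\sec^2t\,\Big(-\Delta_{\Sp^{n-1}}+\tfrac{(n-1)(n-3)}4\Big).
\end{equation}
On functions of the distance $r$ from a pole this is $-\partial_r^2+\frac{(n-1)(n-3)}{4\sin^2r}$. If $D=\pi$ and $a=\nu(\nu-1)$ with $\nu\ge1$, the first two eigenfunctions of the model are $\cos^\nu t$ and $\sin t\cos^\nu t$, with eigenvalues $\nu^2$ and $(\nu+1)^2$.

\begin{lemma}\label{lam}
A convex domain of diameter at most $D\le\pi$ in $\Sp^n$ satisfies
\[
\lambda_1\ge\frac{n\pi^2}{D^2},\qquad\Lambda\ge\frac{(n-1)(n-3)}{4\sin^2(D/2)},\qquad\text{and hence}\quad\Lambda\ge \frac{cn^2}{D^2}.
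\]
In $\R^n$ one has $\lambda_1\ge\max\{n\pi^2,n^2/4\}/D^2$.
\end{lemma}
\begin{proof}
On the sphere, the ball of radius $D/2$ has at least the volume of $\Omega$ \cite{BS}, and balls minimize $\lambda_1$ for given volume \cite{Ch}. So it suffices to treat this ball. The second bound follows from the radial form of \eqref{fermi}. For the first, put $k=\pi/D\ge1$ and use Barta's inequality:
\[
-\frac{\Delta\cos kr}{\cos kr}=k^2+(n-1)k\cot r\tan kr\ge nk^2 .
\]
In $\R^n$ the domain lies in a cube of side $D$. Also, the normalized first eigenfunction satisfies $n=-2\int u\,(x-x_0)\cdot\nabla u\le2D\sqrt{\lambda_1}$ for $x_0\in\Omega$.
\end{proof}

\subsection{The ground state diffusion}\label{gsd}
Let $\Omega\subset\R^n$ be convex of diameter $\pi$. Write $\lambda=\lambda_1$, and let $u=e^{-v}$ be the first eigenfunction with $\max u=1$. Then $v\ge0$ and $\Delta v=\lambda+|\nabla v|^2$. By \cite[Theorem 1.5]{AC}, and exhaustion by smooth strictly convex domains,
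\begin{equation}\label{AC}
\big(\nabla v(y)-\nabla v(x)\big)\cdot\frac{y-x}{|y-x|}\ge2\tan\frac{|y-x|}2 .
\end{equation}
The \emph{ground state diffusion} $dX=\sqrt2\,dB-2\nabla v(X)\,dt$ never leaves $\Omega$. Its semigroup $P_t$ has a smooth symmetric kernel $h_t(x,y)$ with respect to the probability measure $\mu$ proportional to $u^2dx$. Since $v$ is convex, two solutions driven by the same noise do not move apart. The log-Harnack and reverse Poincar\'e inequalities
\begin{equation}\label{harn}
P_t\log f(x)\le\log P_tf(y)+\frac{|x-y|^2}{4t},\qquad|\nabla P_tf|^2\le\frac{P_t(f^2)}{2t},
\end{equation}
for bounded $f$, positive in the first case, are standard consequences \cite{BGL,W13}. Both follow from Girsanov's theorem, since an added drift of size $|x-y|/t$ makes the two solutions meet by time $t$.

\begin{lemma}\label{heat}
\begin{enumerate}
\item[(a)] $P_t1_A(x)\log(1/\mu(A))\le\log2+\pi^2/(4t)$ whenever $\mu(A)>0$.
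\item[(b)] $\int v\,d\mu\le n/2$.
\item[(c)] Starting from $x$, the law of $X_t$ is $g^2dy$ with $g\in H^1_0(\Omega)$ and $\int|\nabla g|^2=\lambda+J_t(x)$, whenever $J_t(x):=\int|\nabla_y\sqrt{h_t(x,y)}|^2d\mu(y)$ is finite. Moreover $\int J_t\,d\mu\le n/(8t)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), take $f=1+1_A/\mu(A)$ in \eqref{harn}, integrate in $y$ and use Jensen's inequality. For (b), let $v(x_0)=0$ and integrate $v\le\nabla v\cdot(x-x_0)$ by parts against $e^{-2v}$. The first claim of (c) is the identity $\int|\nabla(fu)|^2=\int(\lambda f^2+|\nabla f|^2)u^2$. By duality, the second inequality in \eqref{harn} gives $\int|\partial_{x_i}h_t|^2h_t^{-1}d\mu(y)\le1/(2t)$. Sum over $i$, integrate in $x$, and use the symmetry of $h_t$.
\end{proof}

\section{Proof of Theorem \ref{comp}}
\subsection{A four-point maximum principle}
\begin{proposition}\label{four}
Let $\Omega\subset\Sp^n$ be convex with $\diam\Omega\le D\le\pi$. Let $\varphi>0$ be smooth and even on $(-\frac D2,\frac D2)$, and put $U=\varphi''/\varphi$. Let $w>0$ be smooth and nondecreasing on $(0,\frac D2)$. Suppose that on $(0,\frac D2)$
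\[
(\Lambda+U)\cos^2t\ \text{ is nonincreasing},\qquad w''+2\frac{\varphi'}\varphi w'\le-\Gamma_0w .
\]
Then $\Gamma(\Omega)\ge\Gamma_0$.
\end{proposition}
\begin{proof}
Choose smooth domains $A_-$ and $A_+$ compactly contained in the two nodal domains of a second eigenfunction. The number $\lambda_*=\frac12(\lambda_1(A_-)+\lambda_1(A_+))$ can be made arbitrarily close to $\lambda_2$. So it suffices to prove $\lambda_*-\lambda_1\ge\Gamma_0$. Let $e^{-v_\pm}$ and $e^{-v}$ be first eigenfunctions of $A_\pm$ and $\Omega$.

For orthonormal $m,e\in\R^{n+1}$ let $\gamma(t)=m\cos t+e\sin t$, and set
\begin{align*}
W(m,e,r)&=\tfrac12\big(v_-(\gamma(-r))+v_+(\gamma(r))\big),&f&=e^{-W}\cos^{\frac{n-1}2}r,\\
V(m,e,s)&=\tfrac12\big(v(\gamma(-s))+v(\gamma(s))\big),&g&=e^{-V}\cos^{\frac{n-1}2}s.
\end{align*}
We maximize
\[
\frac{f(r)}{w(r)\varphi(r)}\cdot\frac{\varphi(s)}{g(s)}\qquad\text{over }\ \gamma(\pm r)\in A_\pm,\quad0\le s\le r<\tfrac\pi2 .
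\]
Here $r$ stays in a compact subset of $(0,\frac D2)$, and by convexity $\gamma(\pm s)$ stay in a compact subset of $\Omega$. Since $f\to0$ when an endpoint approaches $\partial A_\pm$, the maximum is attained.

Complete $m,e$ to an orthonormal basis by $e_1,\dots,e_{n-1}$. Let $T$, $M_i$ and $E_i$ denote differentiation along the rotations of the planes $(m,e)$, $(m,e_i)$ and $(e,e_i)$. Under these rotations $\gamma(t)$ has velocity $\gamma'(t)$, $e_i\cos t$ and $e_i\sin t$, respectively. Hence
\[
\tfrac12\big(|\nabla v_-|^2+|\nabla v_+|^2\big)=W_r^2+(TW)^2+\frac{\sum(M_iW)^2}{\cos^2r}+\frac{\sum(E_iW)^2}{\sin^2r}.
\]
Under the second rotation the covariant acceleration of $\gamma(t)$ is $\sin t\cos t\,\gamma'(t)$, so
\[
\sum M_i^2W=\cos^2r\,\Big(\tfrac12(\Delta v_-+\Delta v_+)-W_{rr}+(n-1)\tan r\,W_r\Big).
\]
Inserting $\Delta v_\pm=\lambda_1(A_\pm)+|\nabla v_\pm|^2$ gives
\begin{equation}\label{ident}
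\begin{split}
\sum M_i^2W={}&\cos^2r\,\Big(\lambda_*+\tfrac{(n-1)^2}4+\frac{f''}f\Big)-\tfrac{(n-1)(n-3)}4\\
&+\sum(M_iW)^2+\cos^2r\,(TW)^2+\cot^2r\sum(E_iW)^2 .
\end{split}
\end{equation}
The same identity holds with $V,g,s,\lambda_1$ in place of $W,f,r,\lambda_*$. If $s=0$, then $E_iV=0$ and the last term is absent.

At the maximum, $W-V$ is minimal as a function of $(m,e)$. So $W$ and $V$ have the same derivatives along $T,M_i,E_i$, and $\sum M_i^2W\ge\sum M_i^2V$. Since $s\le r$, the second line of \eqref{ident} is at least as large for $V$ as for $W$. Therefore
\begin{equation}\label{key}
\cos^2r\,\Big(\lambda_*-\lambda_1+\Lambda+\frac{f''}f(r)\Big)\ge\cos^2s\,\Big(\Lambda+\frac{g''}g(s)\Big).
\end{equation}

Case 1: $s<r$. Then $f/(w\varphi)$ has a local maximum at $r$, so $f''/f\le(w\varphi)''/(w\varphi)\le U(r)-\Gamma_0$. The even function $g/\varphi$ has a local minimum at $s$, so $g''/g\ge U(s)$. Now \eqref{key} and the monotonicity assumption give $\lambda_*-\lambda_1\ge\Gamma_0$.

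Case 2: $s=r$. Varying $r$ and $s$ together shows that $f/(wg)$ has a local maximum at $r$. Increasing $r$ alone gives $(f/(w\varphi))'\le0$, and so $g'/g\le\varphi'/\varphi$. Thus
\[
\frac{f''}f\le\frac{(wg)''}{wg}=\frac{g''}g+\frac{w''+2w'g'/g}w\le\frac{g''}g-\Gamma_0,
\]
and \eqref{key} gives the same conclusion.
\end{proof}

\subsection{Choice of the model}
\begin{proof}[Proof of Theorem \ref{comp}]
For \eqref{comp1}, let $\varphi$ and $w\varphi$ be the first two model eigenfunctions, positive on $(0,\frac D2)$. There $\varphi^2w'$ decreases to $0$, so $w'>0$. Also $(\Lambda+U)\cos^2t=a+(\Lambda-\bar\lambda_1)\cos^2t$ is nonincreasing. Proposition \ref{four} applies with $\Gamma_0=\bar\lambda_2-\bar\lambda_1$.

For \eqref{comp2}, take $\nu=\sqrt\Lambda$, $\varphi=\cos^\nu t$ and $w=\sin t$. Then $(\Lambda+U)\cos^2t$ is constant, and $\Gamma_0=2\nu+1$. If $D<\pi$, the solution of $w''-2\nu\tan t\,w'=-\Gamma_0w$ with $w(0)=0$, $w'(0)=1$ is still increasing on $[0,\frac D2]$ for slightly larger $\Gamma_0$. So the inequality is strict. If $\diam\Omega=\pi$, the closed cone over $\Omega$ contains a line, so $\Omega=(-\frac\pi2,\frac\pi2)\times\omega$ in Fermi coordinates. By \eqref{fermi}, the first eigenfunction times $\sin t$ is then an eigenfunction with eigenvalue $\lambda_1+2\nu+1$, and equality holds. Finally, $\Omega$ lies in a hemisphere, so $\lambda_1\ge n$, with equality only for the hemisphere itself.
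\end{proof}

\begin{remark}
The inequality \eqref{comp2} can also be derived from the Brascamp--Lieb theorems \cite{BL}, applied to the harmonic oscillator on the cone over $\Omega$.
\end{remark}

We will need the following explicit version of \eqref{comp1}.

\begin{corollary}\label{expl}
Let $\Omega\subset\Sp^n$ be convex of diameter $D$, and let $k=\pi/D$. Then $\mathcal E=\Gamma(\Omega)-3k^2$ is positive, and $\mathcal E(\mathcal E+5k^2)\ge\Lambda/2$.
\end{corollary}
\begin{proof}
Let $x>0$ solve $x(x+5k^2)=\Lambda/2$. Put $b=x/(2k^2)$ and $z=\sin^2kt$, and take $\varphi=e^{-bz}\cos kt$ and $w=e^{bz/3}\sin kt$. Differentiation gives
\[
U=k^2\big(-1-2b+8bz+4b^2z(1-z)\big),\qquad U-\frac{(w\varphi)''}{w\varphi}=k^2\Big(3+2b+\tfrac{20}9b^2z(1-z)\Big).
\]
So we may take $\Gamma_0=3k^2+x$. Since $0\le z'\le2k^2\tan t$, we have $U'\le2(x^2+4k^2x)\tan t$. Since $\Lambda\ge2k^2$ and $k\ge1$, we have $\Lambda+U\ge\Lambda/2-x\ge x^2+4k^2x$. Hence $U'\le2(\Lambda+U)\tan t$, which is the monotonicity required in Proposition \ref{four}.
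\end{proof}

\section{Proof of Theorem \ref{euc}}
We normalize $D=\pi$ and use the notation of \S\ref{gsd}. A \emph{chord} is a triple $(m,e,r)$ with $|e|=1$, $r>0$ and $m\pm re\in\Omega$. Its \emph{deficit} is $\delta=\frac\pi2-r$. For two chords, averaging the inequalities $|m-m'\pm(re+r'e')|^2\le\pi^2$ gives
\begin{equation}\label{chords}
|m-m'|^2\le2\pi(\delta+\delta')+3|e-e'|^2 .
\end{equation}
Thus long, nearly parallel chords are close to each other. We will show that a gap near $3$ produces such chords through a random point whose energy is controlled by $\lambda$. The uncertainty principle then limits how close they can be.

\subsection{An initial chord}
On the space of chords define $p\in\R^n$, $F\in\R$ and $q\perp e$ by
\[
\nabla v(m\pm re)=p\pm(Fe+q),
\]
and put
\[
V=\tfrac12\big(v(m+re)+v(m-re)\big),\quad\sigma=V+\log\cos r,\quad Z=F-\tan r,\quad S=\arctan F-r .
\]
By \eqref{AC}, $Z\ge0$ and $S\ge0$. Also $\sigma_r=Z$, so $\sigma\ge v(m)\ge0$. Let $\Delta^\perp$ be the Laplacian in $m$ along $e^\perp$. The generator of the coupling by reflection is
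\[
L=\Delta^\perp+\partial_r^2-2p\cdot\nabla_m-\tfrac2r\,q\cdot\nabla_e-2F\partial_r .
\]
On functions of either endpoint it acts as $\Delta-2\nabla v\cdot\nabla$, which annihilates the components of $\nabla v$. Hence
\begin{equation}\label{LF}
LF=-\tfrac2r|q|^2,\qquad LV=\lambda-|p|^2-|q|^2-F^2 .
\end{equation}

\begin{lemma}\label{start}
For $0<\beta<\frac12$ there are positive numbers $\eps_0(\beta)$ and $\eta(\beta)$, independent of $n$ and $\Omega$, with $\eta(\beta)\to0$ as $\beta\to0$, such that the following holds. If $\Gamma\le3+\eps$ and $0<\eps<\eps_0(\beta)$, then some chord has $\delta=\beta$ and $S\le(1+\eta(\beta))\frac\pi{12}\eps$.
\end{lemma}
\begin{proof}
First we show that for every smooth $w>0$ on $(0,\frac\pi2)$,
\begin{equation}\label{gapF}
\Gamma\ge\inf_{\text{chords}}\frac{2Fw'-w''}w .
\end{equation}
Take $A_\pm$, $v_\pm$ and $\lambda_*$ as in Proposition \ref{four}, and let $f_\pm=v-v_\pm$, evaluated at $m\pm re\in A_\pm$. Then $Lf_\pm=\lambda-\lambda_1(A_\pm)-|\nabla f_\pm|^2$. At a maximum of $\frac12(f_-+f_+)-\log w(r)$ we have $|\nabla f_\pm|=|w'|/w$. Applying $L$ there gives $\lambda_*-\lambda\ge(2Fw'-w'')/w$, which proves \eqref{gapF}.

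Let $r_0=\frac\pi2-\beta$. Choose a smooth $0\le\chi\le1$ which equals $1$ on $[0,r_0-\beta]$ and $0$ on $[r_0,\frac\pi2]$. Set
\[
b(r)=2\chi(r)\Big(1+\frac{2r}{\sin2r}\Big),\qquad\bar b=\frac4\pi\int_0^{\pi/2}b(r)\sin^22r\,dr .
\]
Then $\bar b\to6$ as $\beta\to0$. Put $\alpha=(1+\beta)\eps/\bar b$, $k=1+\alpha$ and $\psi(r)=k\tan kr$, with $\eps$ so small that $kr_0<\frac\pi2$.

Suppose that $F\ge\psi$ on all chords with $r=r_0$. For $\zeta>0$ consider $H=F-\psi+\zeta(V+\lambda)$ on $\{r\le r_0\}$. It is positive for small $r$, for $r=r_0$, and when an endpoint is near $\partial\Omega$. Since $\psi''=2\psi\psi'$ and $\psi'\ge1$, \eqref{LF} gives $LH\le2\psi'H$. So $H$ has no negative minimum. Letting $\zeta\to0$, we get $F\ge\psi$ for $r\le r_0$. By convexity of $\psi$ in $k$, and \eqref{AC}, all chords then satisfy $F\ge(1+\frac\alpha2b)\tan r$.

Define $z$ by $z'(r)\sin^22r=\int_0^r(b(t)-\bar b)\sin^22t\,dt$. Then $|z'|\le C_\beta\sin2r$, so $w=e^{\alpha z}\sin r$ is increasing for small $\eps$. Consequently
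\[
\frac{2Fw'-w''}w\ge3+\alpha(b-z''-4z'\cot2r)-C_\beta\alpha^2=3+(1+\beta)\eps-C_\beta\alpha^2 .
\]
For small $\eps$ this contradicts \eqref{gapF}. Hence some chord has $r=r_0$ and $F<\psi(r_0)$. For this chord,
$S\le\alpha(r_0+\sin r_0\cos r_0)+C_\beta\alpha^2\le\frac\pi2\alpha$ when $\eps$ is small.
\end{proof}

\subsection{Flow to long chords}
We reverse the drift of $r$ and use $\tilde L=L+4F\partial_r$. Its diffusion is
\begin{equation}\label{sde}
dm=\sqrt2\,\Pi\,dB-2p\,dt,\qquad de=-\tfrac2r\,q\,dt,\qquad dr=\sqrt2\,db+2F\,dt .
\end{equation}
Here $\Pi$ is the projection onto $e^\perp$, and $B$, $b$ are independent Brownian motions in $\R^n$ and $\R$. For $\vartheta=\arctan F$, \eqref{LF} gives $L\vartheta\le-2F\vartheta_r^2$. It follows that
\begin{equation}\label{LS}
\tilde LS\le-2F(\vartheta_r-1)^2\le0 .
\end{equation}
From \eqref{LF} and $V_r=F$ we also get
\begin{equation}\label{Lsig}
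\tilde L\sigma=\lambda-1-|p|^2-|q|^2+4FZ-Z^2 .
\end{equation}
We always stop the process so that $F$ stays bounded and $r\ge1$. Then $r$ stays away from $\frac\pi2$, $\tilde L\sigma$ is bounded above, and $\sigma\to\infty$ when an endpoint approaches $\partial\Omega$. So the endpoints do not reach $\partial\Omega$, and $S$ and $\delta$ are nonnegative supermartingales.

Consider now a sequence of domains, possibly of varying dimension, and positive numbers $\eps,\theta$ depending on the index, such that
\[
\Gamma\le3+\eps,\qquad\theta\to0,\qquad\delta_0:=\eps/\theta^2\to0 .
\]
We suppress the index and discard finitely many terms when needed. Let $\beta\to0$ so slowly that $\eps<\eps_0(\beta)$ and that $M=\exp(\beta^{-8})$ satisfies
\begin{equation}\label{slow}
M^N(\theta+\delta_0)\to0\quad\text{for every fixed }N .
\end{equation}

\begin{proposition}\label{random}
Let $0<t_0\le\beta^8$. There are a unit vector $e_0$, a random point $X\in\Omega$, an event $G$ of probability $1-o(1)$, and on $G$ a random chord containing $X$, such that:
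\begin{enumerate}
\item[(i)] $X$ has density $g^2$, where $g\in H_0^1(\Omega)$ and $\int|\nabla g|^2\le\lambda+Mn/t_0$;
\item[(ii)] on $G$ we have $\delta=\delta_0$, $|e-e_0|^2\le\theta^{1/2}t_0$ and $\sigma\le Mn+1$;
\item[(iii)] $\E[S1_G]\le(1+o(1))\frac\pi{12}\eps$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: two interior points.} Start \eqref{sde} at the chord of Lemma \ref{start}. Let $\tau_0$ and $\tau_1$ be the first times at which $\delta=\beta^3$ and $\delta=\delta_0$. Define a Brownian motion $b'$ by $db'=db$ before $\tau_0$ and $db'=e\cdot dB$ afterwards. Let
\[
ds=\sqrt2\,db'-2\tan s\,dt,\qquad s(0)=r(0),\qquad x_\pm=m\pm se .
\]
Put $c_\pm=p\pm(\frac srq+e\tan s)$ and $a_\pm=\nabla v(x_\pm)-c_\pm$. With the Brownian motions $dB_\pm=\Pi\,dB\pm e\,db'$ we have
\begin{equation}\label{pert}
dx_\pm=\sqrt2\,dB_\pm-2\nabla v(x_\pm)\,dt+2a_\pm\,dt,\qquad dr=\sqrt2\,db+2\tan r\,dt+2Z\,dt .
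\end{equation}
After $\tau_0$, each of $(B_+,b)$ and $(B_-,b)$ is a Brownian motion in $\R^{n+1}$.

Let $\tau$ be the minimum of $\tau_1$ and the first time at which one of the following occurs:
\begin{enumerate}
\item $S=\theta\delta_0$;
\item $s$ leaves $(1,\frac\pi2-2\beta^2)$;
\item the time equals $\beta$;
\item $\delta$ returns to $\beta^2$ after $\tau_0$;
\item $\int_0^t(Z^2+|a_+|^2+|a_-|^2)$ reaches $1$.
\end{enumerate}
Up to time $\tau$, the difference $r-s$ increases before $\tau_0$ and is at least $\beta^2$ afterwards. Hence $x_\pm$ lie on the chord, and $\Xi=\sigma(m,e,r)-\sigma(m,e,s)\ge0$. Initially $\Xi=0$.

\emph{Step 2: the perturbations in \eqref{pert} are small.} By It\^o's formula, $v(x_\pm)$ has drift $\lambda+|a_\pm|^2-|c_\pm|^2$, and $\log\cos s$ has drift $\tan^2s-1$. Moreover $\frac12(|c_+|^2+|c_-|^2)=|p|^2+\frac{s^2}{r^2}|q|^2+\tan^2s$. Subtracting from \eqref{Lsig}, we find that the drift of $\Xi$ is
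\[
4FZ-R,\qquad R:=Z^2+\Big(1-\frac{s^2}{r^2}\Big)|q|^2+\tfrac12\big(|a_+|^2+|a_-|^2\big).
\]
Both $\lambda$ and $|p|^2$ have cancelled. Before $\tau$ we have $F=\cot(\delta-S)$ with $S\le\theta\delta_0\le\delta/2$, so $FZ\le C\theta\delta_0\delta^{-3}$. Since $\tilde L\delta^{-1}\ge2\delta^{-3}$, we have $\E\int_0^\tau\delta^{-3}dt\le1/\delta_0$. By localization and Fatou's lemma,
\begin{equation}\label{entropy}
\E\,\Xi(\tau)+\E\int_0^\tau R\,dt\le C\theta .
\end{equation}

Next we check that each of the rules (1)--(5) stops the process with probability $o(1)$. For (1), $S$ is a nonnegative supermartingale starting at $O(\eps)$, while $\theta\delta_0=\eps/\theta$. For the upper end in (2), $\tan s$ is a positive local martingale starting at $\cot\beta$. For the lower end, $\cos^2s$ starts below $\beta^2$ and has drift at most $6$ during a time at most $\beta$. For (3), $r$ has positive drift and has to travel less than $\beta=o(\sqrt\beta)$. For (4), $\delta$ is a nonnegative supermartingale. For (5), use \eqref{entropy}.

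On $[\tau_0,\tau]$ we have $1-s^2/r^2\ge c\beta^2$, so $|de/dt|^2\le C\beta^{-2}R$. Thus \eqref{slow} and \eqref{entropy} show that, with probability $1-o(1)$,
\begin{equation}\label{good1}
\tau=\tau_1,\qquad\Xi(\tau)\le1,\qquad\int_{\tau_0}^{\tau}\Big|\frac{de}{dt}\Big|^2dt\le\tfrac12\theta^{1/2}.
\end{equation}

\emph{Step 3: change of measure.} After $\tau$, freeze $e$ and continue $x_\pm$ and $r$ by \eqref{pert} with $a_\pm=0$ and $Z=0$. We replace $\tan r$ by $0$ for $r<0$ and stop $r$ at $\tau_1$, which is then almost surely finite.

Let $\PP$ be the original probability measure. By rule (5), Girsanov's theorem gives equivalent measures $\QQ_\pm$ which remove the terms $a_\pm$ and $Z$ from \eqref{pert} after $\tau_0$. The relative entropy of $\PP$ with respect to $\QQ_\pm$ is at most $\E\int_0^\tau(Z^2+|a_\pm|^2)\,dt\le C\theta$. By Pinsker's inequality the three measures differ by $O(\theta^{1/2})$ in total variation. So ``with probability $1-o(1)$'' has the same meaning for all of them.

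Under $\QQ_\pm$, conditionally on the past at any stopping time not less than $\tau_0$, the futures of $r$ and $x_\pm$ are independent, and $x_\pm$ is the ground state diffusion. Indeed they solve autonomous equations with locally Lipschitz coefficients, driven by independent Brownian motions.

With probability $1-o(1)$ we have $\tau_1-\tau_0\ge\beta^7$. This is because $\delta$ must pass from $\beta^3$ to $\beta^3/2$, and until then its drift is $O(\beta^{-3})$. On this event let $T$ be the time of the form $\tau_0+jt_0$, $j\in\mathbb N$, for which $t'=\tau_1-T\in[t_0,2t_0)$. Then $T-\tau_0\ge\beta^7/2$.

By Lemma \ref{heat}(b),(c), the sets $\{v>Mn\}$ and $\{J_{t'}>Mn/t_0\}$ have $\mu$-measure at most $1/M$. Under $\QQ_\pm$, condition on the past at $\tau_0$ and on the whole path of $r$, and apply Lemma \ref{heat}(a). Since $\beta^{-7}/\log M=\beta$, we obtain with probability $1-o(1)$
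\begin{equation}\label{good2}
\tau_1-\tau_0\ge\beta^7,\qquad v(x_\pm(\tau_1))\le Mn,\qquad J_{t'}(x_+(T))\le Mn/t_0 .
\end{equation}
Let $G$ be the event that \eqref{good1} and \eqref{good2} hold and that $d\QQ_+/d\PP\le1+\theta^{1/4}$. Then $\QQ_+(G)=1-o(1)$. By \eqref{LS} and Lemma \ref{start},
\begin{equation}\label{ES}
\E_{\QQ_+}[S(\tau)1_G]\le(1+o(1))\tfrac\pi{12}\eps .
\end{equation}

\emph{Step 4: fixing the direction.} Take $X=x_+(\tau_1)$ and the chord at time $\tau$. Let $\Theta=(e(T),x_+(T),t')$, with a dummy value if $\tau_1-\tau_0<\beta^7$. Apply the conditional independence of Step 3 at each stopping time $\tau_0+jt_0$. The event $\{T=\tau_0+jt_0\}$, and $\Theta$ on this event, depend only on the past at that time and on the future of $r$. Hence under $\QQ_+$ the conditional law of $X$ given $\Theta$ is $h_{t'}(x_+(T),\cdot)\mu$.

The values of $\Theta$ for which $\QQ_+(G\mid\Theta)\ge1-\QQ_+(G^c)^{1/2}$ have total probability $1-o(1)$. So for one of them \eqref{ES} also holds conditionally. Condition on this value, and put $e_0=e(T)$. This gives (iii). Lemma \ref{heat}(c) and \eqref{good2} give (i). Finally (ii) follows from \eqref{good1}, the Cauchy--Schwarz inequality, and $\sigma\le\Xi+\frac12(v(x_+)+v(x_-))$.
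\end{proof}

Let $Y$ be the projection of $X$ onto $e_0^\perp=\R^{n-1}$, and let $\bar g^2$ be its density. By Cauchy--Schwarz, $\int|\nabla\bar g|^2\le\int|\nabla g|^2$.

\subsection{The uniform bound}
Suppose that Theorem \ref{euc}(a) fails. Then there is a sequence with $\Gamma\le3+\eps$, $\eps>0$, and $\theta:=(\eps\lambda/n^2)^{1/3}\to0$. By Lemma \ref{lam}, $\delta_0=\theta n^2/\lambda\to0$, and $t_0=\beta^8n/\lambda$ is admissible in Proposition \ref{random}. By (i), $\int|\nabla\bar g|^2\le2M^2\lambda$. By (ii) and \eqref{chords}, the values of $Y$ on $G$ lie in a ball of radius $\rho$ with
\[
\rho^2= C(\delta_0+\theta^{1/2}t_0)\le C\theta^{1/2}n^2/\lambda .
\]
Center this ball at the origin, and let $\xi$ be the nearest point projection onto it. Then $|\xi|\le\rho$ and $\operatorname{div}\xi\ge0$, and $\operatorname{div}\xi=n-1$ in the ball. Therefore
\[
(1-o(1))(n-1)\le\int\bar g^2\operatorname{div}\xi\le2\rho\|\nabla\bar g\|_2\le C\theta^{1/4}Mn .
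\]
This contradicts \eqref{slow}, and proves (a).

\subsection{The sharp constant}
We prove the inequality in (b). Its sharpness is shown in \S\ref{examples}. Fix $n$ and put $\eps=\Gamma-3$. Consider a sequence with $\lambda\to\infty$ and $\eps\lambda\to\ell<\infty$. By (a), $\ell>0$. We must show that $\kappa_{n-1}\le\pi^2\ell/3$.

Apply Proposition \ref{random} with $\theta=\eps^{1/20}$, $\delta_0=\eps^{9/10}$ and $t_0=M^2/\lambda$. By \eqref{slow} this is admissible, $\int|\nabla\bar g|^2\le(1+o(1))\lambda$, and on $G$ we have $|e-e_0|=o(\eps^{1/2})$ and $\sigma\le\eps^{-1/5}$.

We first lengthen the chord. On $G$, run \eqref{sde} with fresh noise until the first time $\tau'$ at which $F\ge\eps^{-11/10}$ or $\delta=\eps^{4/5}$. Since $\tilde L\delta=-2F$, the second alternative has probability $o(1)$, and $\E\int_0^{\tau'}F\,dt\le\delta_0$. Hence $\E\int_0^{\tau'}F^2dt\le\eps^{-1/5}$. Since $\tilde L(\eps^{4/5}-\delta)^2\ge2$, we have $\E\tau'\le\eps^{8/5}$. Now \eqref{Lsig}, $Z\le F$ and $\sigma\ge0$ give
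\[
\E\int_0^{\tau'}\big(|p|^2+|q|^2\big)\,dt\le C\eps^{-1/5}.
\]
By Cauchy--Schwarz, the expected displacements of $m$ and $e$ are $O(\eps^{7/10})=o(\eps^{1/2})$. In the first alternative $\delta\le S+\eps^{-11/10}$ at time $\tau'$. After removing from $G$ an event of probability $o(1)$, and using \eqref{LS}, the new chord therefore satisfies
\[
\E[\delta1_G]\le(1+o(1))\tfrac\pi{12}\eps .
\]
Moreover, uniformly on $G$, we have $\delta=o(1)$ and $|e-e_0|=o(\lambda^{-1/2})$, and the whole chord projects to within $o(\lambda^{-1/2})$ of $Y$.

Put $\hat Y=\sqrt\lambda\,Y$ and $\hat\delta=\lambda\delta1_G$. By \eqref{chords}, any two outcomes in $G$ satisfy
\begin{equation}\label{scaled}
|\hat Y-\hat Y'|\le\big(2\pi(\hat\delta+\hat\delta')\big)^{1/2}+o(1).
\end{equation}
As $\E\hat\delta$ is bounded, the laws of $(\hat Y,\hat\delta)$ are tight after translating the domains. Pass to a subsequence converging in law to $(Y_\infty,\delta_\infty)$. Then $\E\delta_\infty\le\pi\ell/12$. By Rellich's theorem $Y_\infty$ has a density $\phi^2$ with $\phi\in H^1(\R^{n-1})$ and $\int|\nabla\phi|^2\le1$. Let $\omega$ be the interior of the convex hull of the support of $\phi$, so that $\phi\in H^1_0(\omega)$.

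We claim that $\lambda_1(\omega)\ge1$. We may assume $\Omega\subset\{|x\cdot e_0|<\frac\pi2\}$, so every chord from $G$ crosses the slab $\{|x\cdot e_0|\le1\}$. A domain $\omega'\Subset\omega$ is compactly contained in the interior of the convex hull of finitely many points of the support. Each of these points is a limit of values of $\hat Y$ on $G$. By convexity, $\Omega$ eventually contains $(-1,1)\times\lambda^{-1/2}\omega'$. Thus $\lambda\le\frac{\pi^2}4+\lambda\,\lambda_1(\omega')$, and the claim follows.

So $\lambda_1(\omega)=1$, and $\phi$ minimizes the Rayleigh quotient of $\omega$. If $\omega$ were unbounded, it would contain a nontrivial translate of itself. The translate of $\phi$ would be a second minimizer, contradicting simplicity. Hence $\omega$ is bounded.

By \eqref{scaled}, any two points $(y,\delta)$, $(y',\delta')$ in the support of the limit law satisfy $|y-y'|^2\le2\pi(\delta+\delta')$. Every coupling of two copies of $Y_\infty$ extends to a coupling of two copies of $(Y_\infty,\delta_\infty)$. Therefore
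\[
\kappa_{n-1}\le\spr(\omega)\le4\pi\,\E\delta_\infty\le\pi^2\ell/3,
\]
as required.

\section{Gap Estimate}
\subsection{Central projection}
Let $\Omega_0\subset\R^n$ be a convex domain which contains the origin and has diameter at most $\pi$. For $0<K\le1$, let $\Omega_K$ be $\Omega_0$ with the metric given by $g^{ij}=(1+K|x|^2)(\delta_{ij}+Kx_ix_j)$. By central projection, this is a convex domain of diameter at most $\pi$ in the sphere of curvature $K$. Multiplication by $(1+K|x|^2)^{-(n+1)/4}$, the square root of the volume density, turns its Dirichlet form into the following form on $L^2(\Omega_0,dx)$:
\[
\int(1+K|x|^2)\big(|\nabla f|^2+K(x\cdot\nabla f)^2\big)-\tfrac{n+1}2K\big(n+\tfrac{n+3}2K|x|^2\big)f^2\ dx .
\]
Let $\ell_i(K)$ be the Dirichlet eigenvalues of $Q_0+KQ_1$, where
\[
Q_0(f)=\int|\nabla f|^2,\qquad Q_1(f)=\int|x|^2|\nabla f|^2+(x\cdot\nabla f)^2\le2\pi^2Q_0(f).
\]
The min-max principle gives
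\begin{equation}\label{proj}
\ell_i(K)-Cn^2K\le\lambda_i(\Omega_K)\le(1+CK^2)\ell_i(K),\qquad\ell_i(0)\le\ell_i(K)\le(1+CK)\ell_i(0).
\end{equation}

\subsection{The lower bound in Theorem \ref{main}}\label{lower}
Since the bound decreases in $D$, we may assume $\diam\Omega=D$. Let $k$ and $\mathcal E$ be as in Corollary \ref{expl}.

Case 1: $\Lambda\ge k^4/100$. Corollary \ref{expl} and Lemma \ref{lam} give $\mathcal E\ge c\sqrt\Lambda\ge cn/D$.

Case 2: $\Lambda<k^4/100$. Now Corollary \ref{expl} gives $\mathcal E\ge c\Lambda/k^2$, and $\Lambda\ge2k^2$ forces $D<\frac14$. Project $\Omega$ centrally to the tangent space at one of its points. The image has diameter $D'\in[D,D\sec^2D]$. Rescale it to a domain $\Omega_0$ of diameter $\pi$, and put $K=(D'/\pi)^2$ and $\lambda=\lambda_1(\Omega_0)$. Then
\[
\lambda_i(\Omega_K)=K\lambda_i(\Omega),\qquad Kk^2=1+O(K),\qquad K\mathcal E=\Gamma(\Omega_K)-3+O(K).
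\]
By \eqref{proj}, $\lambda\le CK\Lambda\le C\mathcal E$. Since $n^2\le C\lambda$, \eqref{proj} and Theorem \ref{euc}(a) also give
\begin{equation}\label{transfer}
K\mathcal E\ge\Gamma(\Omega_0)-3-CK\lambda\ge cn^2/\lambda-CK\lambda .
\end{equation}
Combining these inequalities, we get
\begin{equation}\label{both}
\mathcal E\ge c\lambda\qquad\text{and}\qquad\mathcal E\ge\frac{cn^2}{K\lambda}.
\end{equation}
Their product gives $\mathcal E\ge cn/\sqrt K\ge cn/D$. \qed

\subsection{The upper bound in Theorem \ref{main}}
Use Fermi coordinates, and let $\omega\subset\Sp^{n-1}$ be a ball with center $o$ and radius $\rho<D/2$. Let $\Omega$ be the intersection of $(-\frac\pi2,\frac\pi2)\times\omega$ with the ball of radius $D/2$ about $(0,o)$. It is convex and has diameter at most $D$. It lies in $\{|t|<D/2\}\times\omega$ and contains $\{|t|<D_0/2\}\times\omega$, where $D_0^2=D^2-4\rho^2$. By \eqref{fermi},
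\begin{equation}\label{up}
\Gamma_n(D)\le\bar\lambda_2(a,D_0)-\bar\lambda_1(a,D),\qquad a=\nu(\nu-1),\quad\nu=\tfrac12+\Big(\lambda_1(\omega)+\tfrac{(n-2)^2}4\Big)^{1/2}.
\end{equation}
A radial test function supported in an annulus shows that
\begin{equation}\label{nu}
(\nu-\tfrac12)^2\le\frac{n^2}{4\sin^2\rho'}+\frac{\pi^2}{(\rho-\rho')^2}\qquad(0<\rho'<\rho).
\end{equation}
In particular $\nu\le Cn/\rho$. If $nD\le1$, take $\rho^2=nD^3/16$. Then
\[
\Gamma_n(D)\le\frac{4\pi^2}{D_0^2}-\frac{\pi^2}{D^2}+a\tan^2\frac D2\le\frac{3\pi^2}{D^2}+C\Big(\frac{\rho^2}{D^4}+\frac{n^2D^2}{\rho^2}\Big)\le\frac{3\pi^2}{D^2}+\frac{Cn}D .
\]
In general $\bar\lambda_1(a,D)\ge\nu^2$. Testing $\bar\lambda_2$ with $w\cos^\nu t$ in \eqref{up} gives
\begin{equation}\label{odd}
\Gamma_n(D)\le\frac{\int(w')^2\cos^{2\nu}t\,dt}{\int w^2\cos^{2\nu}t\,dt}\qquad\text{for nonzero odd }w\in C_c^\infty\big(-\tfrac{D_0}2,\tfrac{D_0}2\big).
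\end{equation}
If $nD>1$, take $\rho=D/4$, and scale a fixed odd function to have support in $|t|\le\min\{D/4,\nu^{-1/2}\}$. There the weight is comparable to $1$, so $\Gamma_n(D)\le C(\nu+D^{-2})\le Cn/D$. \qed

\section{Asymptotics of the Optimal Bound}
We now prove Theorem \ref{asym}. The value $\Gamma_n(\pi)=n+2$ is contained in Theorem \ref{comp}.

\subsection{Large dimension}
By \eqref{comp2} and Lemma \ref{lam}, $\liminf\Gamma_n(D)/n\ge1/\sin\frac D2$. Conversely, fix $\rho'<\rho<D/2$ and take $w(t)=w_0(\sqrt\nu\,t)$ in \eqref{odd}, with $w_0$ odd and compactly supported. As $n\to\infty$, the quotient divided by $\nu$ tends to $\int(w_0')^2e^{-t^2}/\int w_0^2e^{-t^2}$. This can be made arbitrarily close to $2$ by letting $w_0$ approximate $t$. By \eqref{nu}, $2\nu\le(1+o(1))n/\sin\rho'$. Now let $\rho'\to D/2$.

\subsection{Small diameter: the lower bound}
From now on $n$ is fixed. Let $u$ be the $L^2$-normalized first eigenfunction of $\Omega_0$, and let $\lambda=\lambda_1(\Omega_0)$.

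\begin{lemma}\label{first}
$\lambda+KQ_1(u)-C(K\lambda)^2\le\ell_1(K)\le\lambda+KQ_1(u)$.
\end{lemma}
\begin{proof}
For the upper bound, test with $u$. For the lower bound, let $f=\alpha u+f_1$ have norm one, with $\alpha\ge0$ and $f_1\perp u$. Since $\Gamma(\Omega_0)\ge3$, we have $E:=Q_0(f)-\lambda\ge3\|f_1\|^2$. So $Q_0(f-u)\le E+2\lambda\|f_1\|^2\le2\lambda E$. Cauchy--Schwarz for $Q_1$ gives $Q_1(f)\ge Q_1(u)-C\lambda\sqrt E$. Finally, $E-CK\lambda\sqrt E\ge-C^2(K\lambda)^2$.
\end{proof}

For the lower bound in \eqref{twoterm}, it suffices to consider domains of diameter $D\to0$ with $\mathcal E=O(1/D)$. Corollary \ref{expl} gives $\Lambda=O(D^{-3})$, so we are in Case 2 of \S\ref{lower}. By \eqref{both}, $K$ is comparable to $\lambda^{-2}$, and by \eqref{transfer}, $\Gamma(\Omega_0)$ is bounded.

We interpolate between curvature $0$ and the larger curvature $K_1=\lambda^{-3/2}$. Put $\gamma=\ell_2-\ell_1$. By \eqref{proj}, $\Gamma(\Omega_{K'})=\gamma(K')+O(K')$ for $K'\le K_1$.

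Consider the operator $-\frac{d^2}{dt^2}+(\lambda-2)\sec^2(\sqrt{K_1}\,t)$ on $(-\frac\pi2,\frac\pi2)$. Since $K_1\lambda\to0$, first order perturbation theory gives its first two eigenvalues as
\[
\lambda-2+i^2+K_1\lambda\Big(\frac{\pi^2}{12}-\frac1{2i^2}+o(1)\Big),\qquad i=1,2 .
\]
Here $\frac{\pi^2}{12}-\frac1{2i^2}$ is the mean of $t^2$ with weight $\cos^2t$ or $\sin^22t$, respectively. The first eigenvalue is less than $\lambda_1(\Omega_{K_1})$. So \eqref{comp1}, rescaled to curvature $K_1$, yields
\[
\gamma(K_1)\ge3+\big(\tfrac38-o(1)\big)K_1\lambda .
\]
The sum $\ell_1+\ell_2$ is concave in $K$, because it is the minimum of the traces of $Q_0+KQ_1$ on two-dimensional subspaces. Write $\gamma=(\ell_1+\ell_2)-2\ell_1$ and use Lemma \ref{first} to get
\[
\gamma(K)\ge\Big(1-\frac K{K_1}\Big)\gamma(0)+\frac K{K_1}\gamma(K_1)-CKK_1\lambda^2 .
\]
Here $K/K_1\to0$, and the last term is $o(K\lambda)$. Applying Theorem \ref{euc}(b) to $\gamma(0)$, we conclude that
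\[
K\mathcal E\ge(1-o(1))\Big(\frac{3\kappa_{n-1}}{\pi^2\lambda}+\frac38K\lambda\Big)\ge(1-o(1))\,\frac3\pi\sqrt{\frac{\kappa_{n-1}K}2}.
\]
Since $\pi\sqrt K/D\to1$, this is the lower bound in \eqref{twoterm}.

\subsection{Small diameter: nearly optimal domains}\label{examples}
Fix a bounded convex domain $\omega\subset\R^{n-1}$ containing $0$, with normalized first eigenfunction $\phi$, and fix a small $\eta>0$. Constants may now depend on $\omega$, and $o(\cdot)$, $O(\cdot)$ also on $\eta$. By Kantorovich duality \cite[Theorem 1.3]{Vi}, there is a function $f$ on $\omega$ with
\[
f(y)+f(y')\ge|y-y'|^2+\eta,\qquad2\int f\phi^2\le\spr(\omega)+2\eta .
\]
Indeed, take the average of two dual potentials, plus a constant. Each potential may be taken to be a supremum of functions $|y-y'|^2-\text{const}$, with $y'\in\omega$. So $f$ is convex, with Lipschitz constant at most $2\diam\omega$. It is positive, as $y=y'$ shows.

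For $\rho\to0$ put $h=\rho^2f/(2\pi)$ and $\bar h=\int h\phi^2$, and let
\[
\Omega_0=\big\{(t,\rho y):\ y\in\omega,\ |t|<\tfrac\pi2-h(y)\big\}.
\]
This domain is convex. Its diameter is at most $\pi$, because
\[
(\pi-h(y)-h(y'))^2+\rho^2|y-y'|^2\le\pi^2-\eta\rho^2+O(\rho^4).
\]
The first eigenvalue of the segment over $y$ is at least $1+4h(y)/\pi$. First order perturbation theory on $\omega$ therefore gives
\begin{equation}\label{ex1}
\lambda\ge\rho^{-2}\lambda_1(\omega)+1+\tfrac4\pi\bar h-o(\rho^2).
\end{equation}

Let $0\le\chi\le1$ be smooth, equal to $0$ for $t\le\frac\pi2-2\eta$ and to $1$ for $t\ge\frac\pi2-\eta$. Define $\zeta=\sin2t-\chi(t)\sin2h(y)$ for $t\ge0$, and extend it oddly in $t$. Then $\psi=\phi(y)\zeta$ lies in $H^1_0(\Omega_0)$. Integration by parts and the Lipschitz bound give
\[
\int_0^{\frac\pi2-h}(\zeta_t^2-4\zeta^2)\,dt=4h+O(\rho^4),\qquad\rho^{-2}\int_0^{\frac\pi2-h}|\nabla_y\zeta|^2dt\le C\eta\rho^2,
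\]
while the integral of $\zeta^2$ is $\frac\pi4+O(\rho^2)$. Using the equation for $\phi$, we obtain
\begin{equation}\label{ex2}
Q_0(\psi)/\|\psi\|^2\le\rho^{-2}\lambda_1(\omega)+4+\tfrac{16}\pi\bar h+C\eta\rho^2+o(\rho^2).
\end{equation}
The forms $Q_0+KQ_1$ are invariant under $t\mapsto-t$, so the odd function $\psi$ is a test function for $\ell_2(K)$. For $K=0$, \eqref{ex1} and \eqref{ex2} give
\[
\Gamma(\Omega_0)\le3+\rho^2\Big(\frac{3\spr(\omega)}{\pi^2}+C\eta+o(1)\Big).
\]
Since $\rho^2\lambda\to\lambda_1(\omega)$, and $\eta$ and $\omega$ are arbitrary, the constant in Theorem \ref{euc}(b) is sharp.

It remains to add curvature. The explicit form of $\psi$ gives $\|x\cdot\nabla\psi\|=O(\|\psi\|)$ and
\[
Q_1(\psi)/\|\psi\|^2=\lambda\big(\tfrac{\pi^2}{12}-\tfrac18+o(1)\big).
\]
The cylinder $(-\frac\pi2,\frac\pi2)\times\rho\omega$ contains $\Omega_0$ and has gap $3$. Its first eigenvalue is $\lambda-o(1)$, because $\Omega_0$ contains a cylinder shorter by $O(\rho^2)$. So $u$ is within $o(1)$ in $L^2$ of its first eigenfunction, and
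\[
Q_1(u)\ge\int t^2|\nabla u|^2=1+\lambda\int t^2u^2=\lambda\big(\tfrac{\pi^2}{12}-\tfrac12+o(1)\big).
\]
Given a small $D$, let $K=D^2/\pi^2$, and choose $\rho$ by $\rho^4=\pi^2K\lambda_1(\omega)/(8\spr(\omega))$. By Lemma \ref{first} and \eqref{proj},
\[
\Gamma(\Omega_K)\le3+\frac{3\rho^2\spr(\omega)}{\pi^2}+\frac{3K\lambda_1(\omega)}{8\rho^2}+(C\eta+o(1))\rho^2
\le3+\sqrt K\Big(\frac3\pi\sqrt{\frac{\lambda_1(\omega)\spr(\omega)}2}+C\eta+o(1)\Big).
\]
Rescaled to the unit sphere, $\Omega_K$ has diameter at most $D$ and gap $\Gamma(\Omega_K)/K$. Let $D\to0$, then $\eta\to0$, and take the infimum over $\omega$. This gives the upper bound in \eqref{twoterm} and completes the proof of Theorem \ref{asym}. \qed

\end{document}
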